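# Approximating minimum-distortion embeddings into the line and into trees, independently of the spread

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an $n$-point metric that embeds into the real line with distortion $c$, we compute in polynomial time an embedding of distortion $O(c^5)$. This answers the one-dimensional case of a question of Matoušek and Sidiropoulos. For embeddings into trees we obtain distortion $O(c^3\min\{c,\log n\})$. As a consequence, the minimum-dilation spanning tree of any metric can be approximated within $O(n^{2/3}\log^{1/3}n)$.

## 1. Introduction

Let $(X,d)$ be a metric space with $n\ge2$ points and rational distances. Its *spread* $\Delta$ is the ratio of its largest to its smallest nonzero distance. Let $c_{\rm line}$ be the least $c$ for which some $f:X\to\mathbb R$ satisfies
$$d(x,y)\le|f(x)-f(y)|\le c\,d(x,y)\qquad(x,y\in X).$$
Define $c_{\rm tree}$ in the same way, with any edge-weighted tree as the target. The tree may have vertices outside $X$.

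### Previous results

Write $c$ for the relevant optimum.

**The line.** Distortion $O(n)$ is always achievable in polynomial time [M]. Distortion $O(c^2)$ is achievable for unweighted graphs [BDG+], and $c^{O(1)}$ for weighted trees [BCIS]. For general metrics, Bădoiu, Chuzhoy, Indyk and Sidiropoulos [BCIS] obtained $\Delta^{3/4}c^{O(1)}$. They also showed that approximation within roughly $n^{1/12}$ is NP-hard. Bădoiu, Indyk and Sidiropoulos [BIS] then obtained $(c\log n)^{O(\sqrt{\log\Delta})}$.

**Trees.** Unweighted graphs admit constant-factor approximations [BIS, CDN+]. For general metrics, the best bound I know of is again $(c\log n)^{O(\sqrt{\log\Delta})}$ [BIS], besides the bound $n-1$ given by a minimum spanning tree.

Nayyeri and Raichel gave constant-factor approximations for both targets [NR1, NR2]. Their running times involve $\Delta$ raised to a power that grows with $c$.

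Matoušek and Sidiropoulos [MS] proved that in $\mathbb R^k$, $k\ge3$, it is NP-hard to distinguish constant from polynomial distortion. They explicitly left open whether distortion $c^{O(1)}$ is achievable in polynomial time for $k=1$ or $k=2$.

### New results

All our algorithms are deterministic and run in time polynomial in the input length, whatever the value of $c$.

**Theorem 1.** One can compute an embedding of $X$ into the line with distortion $O(c_{\rm line}^5)$.

**Theorem 2.** One can compute an embedding of $X$ into a tree with distortion $O(c_{\rm tree}^3\min\{c_{\rm tree},\log n\})$.

The *dilation* of a spanning tree on $X$ is its distortion when each edge $xy$ has length $d(x,y)$.

**Corollary 3.** For arbitrary metrics, minimum line distortion can be approximated within $O(n^{4/5})$. Minimum tree distortion and the minimum-dilation spanning tree can be approximated within $O(n^{2/3}\log^{1/3}n)$.

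To my knowledge, these are the first guarantees for general metrics that depend on $c$ alone, and the first sublinear approximation ratios. Eppstein [E] asked whether minimum-dilation trees can be approximated. De Berg, Conradi, Kramer, Nusser and Wong [BCK+] recently obtained a sublinear ratio for points in the plane. Corollary 3 needs no geometric assumption.

### The idea and its sources

We adapt two ideas from the work of Benjamini, Braverman, Tzalik and Zakharov [BBTZ] on matching random point sets.

1. *Distortion bounds displacement.* A chain of short steps cannot jump over a point. A low-distortion map therefore preserves betweenness up to an additive error.
2. *Exceptionally close pairs must move together.* They are grouped into components, and the remaining pairs absorb the displacement.

We apply both ideas at every scale, to the unknown optimal embedding. The first lets us reconstruct that embedding at scale $r$ up to displacement $c^{O(1)}r$. This error is harmless for pairs at distance greater than $r$. Closer pairs are kept together and handled at the next scale. The main work is to prevent the losses from multiplying across scales.

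We also use layering partitions and the median argument of [CDN+], and the standard heavy-child argument. The proofs of Theorems 1 and 2 are self-contained.

**Convention.** We describe the algorithms for a given $c$ that is at least the optimum. To remove this assumption, try $c=1,2,4,\dots,O(n)$ and return the best embedding found. Abandon a run if a graph that should be connected is not, or if a required object does not exist. The embedding of distortion $c$ is used only in the analysis.

## 2. The line

Fix $f$ with $d(x,y)\le|f(x)-f(y)|\le c\,d(x,y)$. Let $r_0$ be half the minimum distance, and put
$$r_i=2^ir_0,\qquad \eta_i=c^2r_i.$$

Call $S\subseteq X$ *$i$-tight* if consecutive elements of $f(S)$ differ by at most $cr_i$. Let $\delta_{S,i}$ be the shortest-path metric of the graph on $S$ whose edges are the pairs with $d\le cr_i$, weighted by $d$. For tight $S$, walking through $S$ in the order of $f$ shows that
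$$d(x,y)\le\delta_{S,i}(x,y)\le|f(x)-f(y)|.\tag{1}$$
The *poles* of $S$ are a pair maximizing $\delta_{S,i}$, with ties broken by a fixed rule.

**Lemma 4.** Let $S$ be $i$-tight, and write $\delta=\delta_{S,i}$ and $\eta=\eta_i$. Let $o,o'$ be its poles, with $f(o)\le f(o')$. Let $x_-,x_+$ be its leftmost and rightmost points under $f$.

(a) We have $\delta(o,x_-)\le\eta$ and $\delta(o',x_+)\le\eta$.

(b) Put $\varphi=\delta(o,\cdot)$. If $f(x)\le f(y)$, then $\delta(x,y)\le\varphi(y)-\varphi(x)+3\eta$.

*Proof.* Suppose $f(x)\le f(z)\le f(y)$. Each edge changes $f$ by at most $\eta$. A shortest $x$–$y$ path therefore has a vertex $u$ with $|f(u)-f(z)|\le\eta/2$. By (1),
$$\delta(x,z)+\delta(z,y)\le\delta(x,y)+\eta.$$
Apply this to $(x_-,o,o')$ and $(o,o',x_+)$. The maximality of $\delta(o,o')$ gives (a). Applying it to $(x_-,x,y)$ and using (a) gives (b). ∎

### 2.1 Clusters

Let $\mathcal P_0$ be the partition into singletons. Obtain $\mathcal P_i$ from $\mathcal P_{i-1}$ by repeatedly merging distinct clusters $C,C'$ that satisfy one of these rules:

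- **(M1)** $d(C,C')\le r_i$.
- **(M2)** Some $m\in C$ has $d(m,C')\le cr_i$ and has $\delta_{C,i}$-distance greater than $2\eta_i$ from both poles of $C$.

Neither rule applies to $\mathcal P_0$ with $i=0$. After $1+O(\log\Delta)$ levels only one cluster remains.

Every cluster formed at level $i$ is $i$-tight. For (M1), the sets $f(C)$ and $f(C')$ are within $cr_i$ of each other, so their union is tight.

For (M2), take $y\in C'$ with $d(m,y)\le cr_i$. If $y$ were to the left of the leftmost point $x_-$ of $C$, then (1) would give $\delta_{C,i}(m,x_-)\le f(m)-f(y)\le\eta_i$. By Lemma 4(a), $m$ would be within $2\eta_i$ of a pole. The right side is symmetric. So $f(y)$ lies in the interval spanned by $f(C)$, and the union is tight.

Once no rule applies, tightness and Lemma 4(a) give the following property.

**(∗)** Let $C\in\mathcal P_i$ have extreme points $x_\pm$, and let $y\notin C$ satisfy $f(x_-)<f(y)<f(x_+)$. Then some $m\in C$ has $d(y,m)\le cr_i/2$ and $\delta_{C,i}(m,\{x_-,x_+\})\le3\eta_i$.

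### 2.2 The order

We order each cluster, starting from the singletons. For $S\in\mathcal P_i$, choose a pole $o$ and put $\varphi=\delta_{S,i}(o,\cdot)$. The *children* of $S$ are the clusters of $\mathcal P_{i-1}$ inside it. For a child $C$, let $a_C=\min_C\varphi$ and $b_C=\max_C\varphi$.

List the children by increasing $a_C+b_C$. Inside each child keep its existing order. Reverse that order if necessary, so that a chosen minimizer of $\varphi$ comes no later than a chosen maximizer.

An *inversion* for $f$ is a pair $x\prec y$ with $f(x)>f(y)$.

**Lemma 5.** For each $S\in\mathcal P_i$, after possibly replacing $f$ by $-f$, every inversion in $S$ satisfies $\delta_{S,i}(x,y)\le14\eta_i$.

*Proof.* We use induction, the case $i=0$ being trivial. Write $\delta=\delta_{S,i}$ and $\eta=\eta_i$. Choose the sign of $f$ so that Lemma 4(b) applies to $\varphi$. On each child $C$ we have $\delta\le\delta_{C,i-1}$.

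*Pairs in one child $C$.* If $b_C-a_C\le7\eta$, all such pairs have $\delta\le10\eta$ by Lemma 4(b). Otherwise, let $u\prec v$ be the chosen minimizer and maximizer. Lemma 4(b) gives $f(u)<f(v)$, and $\delta_{C,i-1}(u,v)>7\eta=14\eta_{i-1}$. So the inductive statement for the oriented order of $C$ fails for $-f$, and must hold for $f$. Inversions in $C$ thus have $\delta\le7\eta$.

*Pairs in different children.* We first show that
$$\varphi(y)\notin(a_C+5\eta,\ b_C-5\eta)\qquad(y\in S\setminus C).\tag{2}$$
If $y$ is to the left or right of all of $C$, this follows from Lemma 4(b). Otherwise, (∗) at level $i-1$ puts $y$ within $\delta$-distance $2\eta$ of an extreme point $x_\pm$ of $C$. Lemma 4(b) gives $\varphi(x_-)\le a_C+3\eta$ and $\varphi(x_+)\ge b_C-3\eta$, which proves (2).

Next, distinct children satisfy
$$\min\{b_C-a_{C'},\ b_{C'}-a_C\}\le11\eta.\tag{3}$$
If both $\varphi$-ranges have length at most $11\eta$, the two terms sum to at most $22\eta$. Otherwise, say $b_C-a_C>11\eta$. The set $C'$ is connected by steps that change $\varphi$ by at most $cr_{i-1}\le\eta/2$. So $\varphi(C')$ lies on one side of the interval in (2), and one term in (3) is at most $5\eta$.

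If $C$ precedes $C'$, the first term in (3) attains the minimum. For an inversion with $x\in C$ and $y\in C'$, Lemma 4(b) now gives $\delta(x,y)\le b_C-a_{C'}+3\eta\le14\eta$. ∎

### 2.3 Proof of Theorem 1

Let $x_1\prec\dots\prec x_n$ be the final order. Output
$$g(x_j)=\sum_{k<j}d(x_k,x_{k+1}).$$
The construction takes polynomial time, and $g$ is non-contracting by the triangle inequality. Each cluster is an interval of $\prec$ and carries its own order or the reverse. So Lemma 5 applies to every cluster in the final order.

*The length of one step.* Let $u\prec v$ be consecutive. Their *rank* is the least $k$ for which they lie in a common $S\in\mathcal P_k$. We claim that
$$d(u,v)\le29c^2r_k.\tag{4}$$
Choose the sign of $f$ given by Lemma 5 for $S$. If $f(u)>f(v)$, that lemma proves the claim.

Otherwise, traverse $S$ from $u$ to $v$ in the order of $f$. Some step goes from a point $p\preceq u$ to a point $q\succeq v$. Each of the pairs $(p,u)$ and $(v,q)$ is either an inversion or a repeated point. Hence $d(u,v)\le14\eta_k+cr_k+14\eta_k$, which proves (4).

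*The number of steps.* Fix $x\prec y$ and let $I=\{z:x\preceq z\preceq y\}$. The number of steps of rank $k$ in $I$ is less than the number of clusters of $\mathcal P_{k-1}$ that meet $I$. Two points whose $f$-values differ by at most $r_{k-1}$ lie in the same such cluster, by (M1). So the number of steps of rank $k$ is at most the number of gaps of $f(I)$ longer than $r_{k-1}$.

For a gap of length $\gamma$ we have $\sum_{k:\,r_{k-1}<\gamma}r_k\le4\gamma$. Summing (4) therefore gives
$$g(y)-g(x)\le116c^2\operatorname{diam}f(I).\tag{5}$$

*The extent of $I$.* Let $i$ be least with $r_i\ge d(x,y)$, so that $r_i<2d(x,y)$. By (M1), $I$ lies in one cluster of $\mathcal P_i$. With the sign given by Lemma 5, every $z\in I$ satisfies
$$f(x)-14c\eta_i\le f(z)\le f(y)+14c\eta_i.$$
Thus $\operatorname{diam}f(I)\le57c^3d(x,y)$. By (5), $g(y)-g(x)\le6612\,c^5d(x,y)$. ∎

## 3. Trees

Fix a tree $T\supseteq X$, with its edges viewed as segments, whose metric $|xy|$ satisfies $d(x,y)\le|xy|\le c\,d(x,y)$ on $X$. Write $[x,y]$ for the path in $T$, and put $[W]=\bigcup_{x,y\in W}[x,y]$.

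Call $W\subseteq X$ *$\ell$-dense* if every point of $[W]$ is within $\ell/4$ of $W$ in $T$. The paths between successive points of a chain cover the path between its ends. This gives two facts.

- **(F1)** A set connected by steps of $d$-length at most $\ell/(2c)$ is $\ell$-dense.
- **(F2)** If $A,B$ are $\ell$-dense and $[A]\cap[B]\ne\emptyset$, then $A\cup B$ is $\ell$-dense.

We will split an $\ell$-dense set into $(\ell/1000)$-dense parts, embed the parts recursively, and glue the resulting trees.

### 3.1 Rigidity at one scale

Fix an $\ell$-dense set $W$ and a point $\rho\in W$. Let $G$ be the graph on $W$ whose edges are the pairs with $d\le\ell$, weighted by $d$. Let $\delta$ be its path metric. Put
$$\varphi(x)=\delta(\rho,x),\qquad H(x)=|\rho x|,$$
$$\eta=c\ell,\qquad D=9\eta,\qquad E=11cD=99c^2\ell,\qquad \ell'=\ell/1000.$$
The algorithm knows $\varphi$ but not $H$.

Any $x,y\in W$ are joined by a *tracking walk*: a walk in $G$ of length at most $3|xy|$ whose vertices are within $\ell/4$ of $[x,y]$. If $|xy|\le\ell$, use a single edge. Otherwise, cut $[x,y]$ into $\lceil2|xy|/\ell\rceil$ equal pieces and move each cut point to a nearest point of $W$. Each step then has length at most $\ell$.

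In particular, $G$ is connected, and
$$d(x,y)\le\delta(x,y)\le3|xy|,\qquad |xy|\le c\,\delta(x,y).\tag{6}$$
Edges of $G$ have length at most $\eta$ in $T$, so the following also holds.

**(F3)** For every $m\in[x,y]$, every $x$–$y$ walk in $G$ has a vertex $u$ with $|um|\le\eta/2$.

A *walk above $\theta$* is a walk in $G$ whose vertices all satisfy $\varphi\ge\theta$.

**Lemma 6.** If $x$ and $z$ are joined by a walk above $\varphi(z)-e$, where $e\ge0$, then
$$\delta(x,z)\le\varphi(x)-\varphi(z)+2e+D,\qquad |xz|\le H(x)-H(z)+c(2e+D).$$

*Proof.* Let $m$ be the median of $\rho,x,z$ in $T$. By (F3), there are three vertices within $\eta/2$ of $m$: a vertex $u$ on the given walk, $v$ on a shortest $\rho$–$z$ path in $G$, and $w$ on a shortest $\rho$–$x$ path in $G$. By (6), their mutual $\delta$-distances are at most $3\eta$.

It follows that $\varphi(v),\varphi(w)\ge\varphi(z)-e-3\eta$. Therefore
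$$\delta(v,z)\le e+3\eta,\qquad \delta(x,w)\le\varphi(x)-\varphi(z)+e+3\eta.$$
Adding $\delta(w,v)\le3\eta$ proves the first inequality. For the second, use $|xz|=H(x)-H(z)+2|zm|$ and $|zm|\le c(e+3\eta)+\eta/2$. ∎

### 3.2 Scaffolds

An *$(r,\kappa)$-scaffold* consists of a partition of $W$ into $\ell'$-dense *parts* and a rooted tree of *nodes*, with the following data.

- Each node $v$ has a *level* $s_v\ge0$, a part $P_v$, and a *hub* $h_v\in P_v$. Several nodes may use the same part.
- Each non-root node $v$, with parent $w$, has a *port* $q_v\in P_w$.
- Each $x\in W$ has a *home* node $v$, with $x\in P_v$.

The *entries* of $v$ are the points whose home is $v$ and the ports of its children. Every node counts as its own ancestor. We require the following conditions, ignoring $q_v$ at the root.

- **(S1)** Points with $d(x,y)\le r$ have the same home.
- **(S2)** If $w$ is the parent of $v$, then $s_w\le s_v-D/2$.
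- **(S3)** Both $\varphi(h_v)$ and $\varphi(q_v)$ lie in $[s_v-4D,\ s_v+D]$. The hub $h_v$ is joined to $q_v$, and to every entry of $v$, by walks above $s_v-4D$.
- **(S4)** Suppose $x,y$ are joined by a walk above $\theta$. If $v$ is an ancestor of the home of $x$ but not of the home of $y$, then $s_v\ge\theta-\kappa D$.

We give two constructions. Since $\varphi\le n\ell$, each has $O(n^2)$ nodes and takes polynomial time.

**Lemma 7.** One can compute a scaffold with $r=\ell'/(2c)$ and $\kappa=\lfloor\log_2n\rfloor+1$.

*Proof.* For an integer $j\ge0$, a *$j$-cone* is a component of the subgraph of $G$ induced by $\{\varphi\ge jD\}$. Every $j$-cone has a point with $\varphi<(j+1)D$, as one sees by following a shortest path towards $\rho$.

For a set $C$, put $t(C)=\lfloor\min_C\varphi/D\rfloor$. Say that $C$ *passes* a $j$-cone $K$ if $C$ meets $K$ and $t(C)\le j-2$.

*The parts.* Start with the components of the graph of pairs in $W$ with $d\le r$. They are $\ell'$-dense by (F1). As long as two parts pass the same cone, merge them.

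We check that merging preserves density. Let $K$ be a $j$-cone, and let $m$ be the point of $[K]$ nearest to $\rho$. By (F3), some $u\in K$ has $|um|\le\eta/2$. If $z\in W$ and $m\in[\rho,z]$, then a shortest $\rho$–$z$ path in $G$ also comes within $\eta/2$ of $m$. In that case
$$\varphi(z)\ge\varphi(u)-3\eta\ge(j-1)D.$$
A set $C$ that passes $K$ contains some $x\in K$ and some $z$ with $\varphi(z)<(j-1)D$. Then $m\in[\rho,x]\setminus[\rho,z]\subseteq[C]$. Hence (F2) applies to each merge.

At the end, each cone is passed by at most one part, called its *owner*. Each part is dense, so it induces a connected subgraph of $G$.

*The nodes.* Take one node for each $j$-cone, with level $jD$. Take one node for each part $C$, with level $(t(C)+\frac32)D$. The hub of a node minimizes $\varphi$ on its cone or part, and $P_v$ is the part containing the hub. The home of a point is the node of its part. The root is the $0$-cone $W$. The other nodes have the following parents.

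- If a cone $K$ has an owner $C$, its parent is $C$. Its port minimizes $\varphi$ on $C\cap K$.
- If a $j$-cone has no owner, its parent is the $(j-1)$-cone containing it.
- The parent of a part $C$ is a $(t(C)+1)$-cone of largest cardinality among those meeting $C$. If there is none, the parent is the $t(C)$-cone containing $C$.

In the last two cases the port is the parent's hub.

Conditions (S1) and (S2) are immediate. For (S3), note that the owner $C$ of a $j$-cone $K$ is connected and leaves $K$. So $C\cap K$ has a point with $\varphi<jD+\ell$. The other bounds on $\varphi$ follow from the definitions. The required walks exist inside the enclosing $(j-1)$-cone for a non-root $j$-cone, and inside the enclosing $t(C)$-cone for a part $C$.

*Condition (S4).* Let $j_0=\lfloor\theta/D\rfloor$. If $j_0<\kappa$, there is nothing to prove. Otherwise, for $j\le j_0$, let $K_j$ be the $j$-cone containing $x$ and $y$. Since $2^\kappa>n$, some $j$ with $j_0-\kappa<j\le j_0$ satisfies $|K_j|>|K_{j-1}|/2$.

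Let $w$ be the owner of $K_j$ if it has one, and $K_j$ itself otherwise. Let $\mathcal F$ consist of the parts meeting $K_j$ and the $i$-cones inside $K_j$ with $i\ge j$. Every node of $\mathcal F$ other than $w$ has level at least $jD$ and has its parent in $\mathcal F$:

- For cones this follows from the definition of the parent.
- A part $C\ne w$ in $\mathcal F$ has $t(C)\ge j-1$. If $t(C)\ge j$, its parent is an $i$-cone inside $K_j$ with $i\ge j$. If $t(C)=j-1$, then $C\subseteq K_{j-1}$, and its parent is $K_j$ by the choice of $j$.

The homes of $x$ and $y$ belong to $\mathcal F$, and the root does not. So both paths to the root pass through $w$. All earlier nodes on these paths have level at least $jD>\theta-\kappa D$. ∎

**Lemma 8.** One can compute a scaffold with $r=\ell'/(2c^2)$ and $\kappa=0$.

*Proof.* The parts are the components of the graph of pairs in $W$ with $d\le cr$. They are $\ell'$-dense by (F1).

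For $j\ge0$, let $\Gamma_j$ be the graph on $W$ with two kinds of edges: all pairs with $d\le r$, and all edges of $G$ with both ends in $\{\varphi\ge jD\}$. Thus $G=\Gamma_0\supseteq\Gamma_1\supseteq\cdots$.

A node is a pair $(K,j)$, where $K$ is a component of $\Gamma_j$ and $\min_K\varphi\ge(j-2)D$. We call $j$ its index, and its level is $jD$. The root is $(W,0)$. The parent of any other node $(K,j)$ is the node containing $K$ with the largest index below $j$.

The home of $x$ is the node of largest index containing $x$. The ancestors of this home are exactly the nodes containing $x$. Conditions (S1) and (S2) follow. So does (S4), because a walk above $\theta\ge jD$ lies in $\Gamma_j$.

*Points with the same home lie in the same part.* Let $x,y$ lie in different parts. Some $p\in[x,y]$ has distance greater than $cr/2$ from $W$ in $T$. Otherwise, the closed balls of radius $cr/2$ around $W$ would cover $[x,y]$, giving a chain from $x$ to $y$ with steps at most $cr$.

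Name the points so that the component of $T-p$ containing $x$ does not contain $\rho$. Let $L$ be the set of points of $W$ in that component. Let $Z=\{u\in W:|up|\le\eta\}$. This set is nonempty and has $\delta$-diameter at most $6\eta$. Choose $j$ with
$$(j-1)D\le\max_Z\varphi<jD.$$

No pair with $d\le r$ leaves $L$. Every edge of $G$ leaving $L$ has both ends in $Z$. So no edge of $\Gamma_j$ leaves $L$. Every path in $G$ from $\rho$ to $L$ meets $Z$, so on $L$ we have
$$\varphi\ge(j-1)D-6\eta\ge(j-2)D.$$
The $\Gamma_j$-component of $x$ is therefore a node that does not contain $y$. Hence $x$ and $y$ have different homes.

*Hubs.* For $v=(K,j)$, let $h_v$ minimize $\varphi$ on $K$, and let $P_v$ be its part. Following a shortest path towards $\rho$ shows that $\varphi(h_v)<(j+1)D$.

Suppose $v$ is the home of some $x$. The $\Gamma_{j+1}$-component of $x$ lies in $K$ and is not a node, so $\varphi(h_v)<(j-1)D$. Then $h_v$ lies in no node of index above $j$, so its home is also $v$. Thus $x\in P_v$, as required.

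*Ports.* Let $w$ be the parent of $v=(K,j)$. If $w$ has index $j-1$, put $q_v=h_w$.

Otherwise, the $\Gamma_{j-1}$-component containing $K$ is not a node. Walk in it from $h_v$ until first reaching a point with $\varphi<(j-3)D$, and let $q_v$ be that point. It lies in no node of index at least $j-1$. It shares its $\Gamma_i$-component with $K$ for all $i\le j-1$. So its home is $w$, and $q_v\in P_w$.

In both cases $\varphi(q_v)\le\varphi(h_v)$, and the two points are joined by a walk above $(j-4)D$. All entries of $v$ lie in $K$, which is connected by walks above $(j-2)D$. This proves (S3). ∎

### 3.3 Gluing

The obvious gluing joins each hub to its port. It can lose a constant factor at every scale, because a path may make a detour to reach each hub. We pay for each detour with a shortcut at the port. As a result, the multiplicative constant in the next lemma is the same before and after gluing.

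Put $\beta=10^4(\kappa+1)E$ and $\beta'=\beta/1000$. Thus $\beta'$ is the value of $\beta$ at scale $\ell'$.

**Lemma 9.** Suppose we are given an $(r,\kappa)$-scaffold and, for each part $P$, a tree metric $\tau_P$ on $P$ satisfying
$$d(x,y)\le\tau_P(x,y)\le100|xy|+\beta'.$$
Then one can compute a tree metric $\tau$ on $W$ satisfying
$$d(x,y)\le\tau(x,y)\le100|xy|+\beta.$$
Moreover, if $d(x,y)\le r$, then $\tau(x,y)=\tau_P(x,y)$ for the part $P$ containing both points.

*Proof.* Put $\Lambda=5E+\beta'$. For each node $v$, take a separate copy of the tree for $P_v$, with metric $\tau_v$. For each $v$ with parent $w$, choose $p_v\in P_w$ to minimize
$$d(h_v,p)+\tau_w(p,h_w)\qquad\text{subject to}\qquad\tau_w(p,q_v)\le101\Lambda.$$
Let $\sigma_v$ be the minimum. Join $h_v$ in copy $v$ to $p_v$ in copy $w$ by an edge of length $d(h_v,p_v)$. Represent each point of $W$ in the copy of its home.

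The result is a tree, and $\tau\ge d$ by the triangle inequality. The last assertion of the lemma follows from (S1). It remains to prove the upper bound.

**Step 1: consequences of rigidity.** Let $y$ be a hub or entry of a node in the subtree of $v$. By (S2) and (S3), $y$ is joined to $h_v$ and to $q_v$ by walks above $s_v-4D$. Lemma 6 with $e=5D$ gives
$$\delta(y,h_v)\le\varphi(y)-\varphi(h_v)+11D,\qquad |yh_v|\le H(y)-H(h_v)+E.\tag{7}$$
In the same way $\delta(h_v,q_v)\le16D$, so
$$|h_vq_v|\le2E.\tag{8}$$

**Step 2: climbing between hubs.** We claim that if $w$ is an ancestor of $v$, the distance between their hubs in the new tree is at most
$$100\bigl(H(h_v)-H(h_w)\bigr)+115E.\tag{9}$$

A single step from $v$ to its parent $w$ costs $\sigma_v$. Call the step *near* if $|q_vh_w|\le\Lambda$, and *far* otherwise.

For a near step, $p=h_w$ is feasible. By (7), (S3) and (S2),
$$\sigma_v\le d(h_v,h_w)\le s_v-s_w+16D\le33(s_v-s_w).$$
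So, by (S3), (6) and (7), a whole run of near steps from $u$ to $u'$ costs at most
$$33(s_u-s_{u'})\le33\bigl(3|h_uh_{u'}|+5D\bigr)\le100\bigl(H(h_u)-H(h_{u'})\bigr)+115E.\tag{10}$$

For a far step, consider the point of $[q_v,h_w]$ at distance $\Lambda$ from $q_v$. By density, some $p\in P_w$ is within $\ell$ of it. This $p$ is feasible, since $100(\Lambda+\ell)+\beta'\le101\Lambda$. By (7) and (8), $|q_vh_w|\le H(h_v)-H(h_w)+3E$. Using $101\ell\le2E$, we get
$$\begin{aligned}
\sigma_v&\le(2E+\Lambda+\ell)+100\bigl(|q_vh_w|-\Lambda+\ell\bigr)+\beta'\\
&\le100\bigl(H(h_v)-H(h_w)\bigr)+304E+\beta'-99\Lambda\\
&\le100\bigl(H(h_v)-H(h_w)\bigr)-115E.
\end{aligned}\tag{11}$$
A climb with $k$ far steps has at most $k+1$ runs of near steps. Summing (10) and (11) proves (9).

**Step 3: arbitrary pairs.** Fix $x,y\in W$, and let $w$ be the lowest common ancestor of their homes. If $w$ is the home of $x$, put $a=x$. Otherwise put $a=q_v$, where $v$ is the child of $w$ towards the home of $x$. Define $b$ from $y$ in the same way.

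The distance in the new tree from $x$ to the point $a$ of copy $w$ is at most
$$100\bigl(H(x)-H(a)\bigr)+300\Lambda.\tag{12}$$
This is trivial if $w$ is the home of $x$. Otherwise, let $h$ be the hub of the home of $x$, and add the following bounds.

- From $x$ to $h$: at most $100(H(x)-H(h)+E)+\beta'$, by (7).
- From $h$ to $h_v$: at most $100(H(h)-H(h_v))+115E$, by (9).
- From $h_v$ through $p_v$ to $q_v$: at most $2E+202\Lambda$, by (8) and feasibility.

Since $H(h_v)\ge H(a)-2E$ and $417E+\beta'\le84\Lambda$, this proves (12). The same bound holds for $y$ and $b$.

Let $z$ minimize $\varphi$ on a tracking walk from $x$ to $y$. By Step 1 and (S4) with $\theta=\varphi(z)$, the point $a$ is joined to $z$ by a walk above $\varphi(z)-(\kappa+4)D$. Lemma 6 gives
$$|az|\le H(a)-H(z)+(\kappa+1)E,$$
and likewise for $b$. Combine these bounds with (12) and $\tau_w(a,b)\le100(|az|+|bz|)+\beta'$:
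$$\tau(x,y)\le100\bigl(H(x)+H(y)-2H(z)\bigr)+600\Lambda+200(\kappa+1)E+\beta'.$$
Finally, $H(x)+H(y)-2H(z)\le|xz|+|yz|\le|xy|+\ell/2$. Since $\beta'=10(\kappa+1)E$,
$$\tau(x,y)\le100|xy|+9211(\kappa+1)E\le100|xy|+\beta.\qquad∎$$

### 3.4 Proof of Theorem 2

By (F1), $X$ is $\ell$-dense for $\ell=2c\operatorname{diam}X$. Build a scaffold, recurse on each part at scale $\ell'$, and apply Lemma 9. Singletons are the base case. Use the same scaffold construction throughout the recursion.

*Running time.* An $\ell$-dense set is a singleton once $\ell$ is below the minimum distance, because $G$ is connected. The recursion therefore has depth $O(\log(2c\Delta))$. At each depth the sets are disjoint. Each part is solved once, however many copies of its tree are used.

After gluing, repeatedly delete leaves and suppress degree-two vertices that do not represent points of $W$. This leaves $O(|W|)$ vertices. All edge lengths are sums of input distances, and the number of summands grows by at most a polynomial factor per level. So the running time is polynomial in the input length.

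*Distortion.* Lemma 9 maintains its own hypothesis by induction. The ratio $\beta/r$ is the same at every scale. If $d(x,y)>r$, then
$$\tau(x,y)\le(100c+\beta/r)\,d(x,y).$$
If $d(x,y)\le r$, the distance $\tau(x,y)$ is inherited unchanged from a part, and the same bound holds by induction.

With Lemma 7, $\beta/r=O(c^3\log n)$. With Lemma 8, $\beta/r=O(c^4)$. Run both versions and keep the better tree. ∎

## 4. Proof of Corollary 3

For the line, take the better of Theorem 1 and the $O(n)$-distortion embedding of [M]. With $c=c_{\rm line}$, the ratio is $O(\min\{c^4,n/c\})=O(n^{4/5})$.

For trees we use Gupta's theorem [G]: given a weighted tree and a subset $X$ of its vertices, one can compute in polynomial time a weighted tree on $X$ alone whose distances are between $1$ and $8$ times the original ones.

Apply it to the output of Theorem 2, and then shorten each edge $xy$ to $d(x,y)$. The result is a spanning tree of dilation $O(c^3\log n)$, where $c=c_{\rm tree}$. A minimum spanning tree has dilation at most $n-1$, since no edge on its $x$–$y$ path is longer than $d(x,y)$. Both optima in the corollary are at least $c$. The better of the two trees therefore has ratio
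$$O(\min\{c^2\log n,\ n/c\})=O(n^{2/3}\log^{1/3}n).\qquad∎$$

I do not claim that the exponents are optimal. This paper does not settle whether trees admit a constant-factor approximation, nor the case $k=2$ of the question in [MS].
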